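\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\db}[1]{[\hspace{-0.2ex}[{#1}]\hspace{-0.2ex}]}
\newcommand{\ctens}{\mathbin{\widehat{\otimes}}}
\newcommand{\iso}{\cong}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\textnormal{Hom}}
\newcommand{\End}{\textnormal{End}}
\newcommand{\Out}{\textnormal{Out}}
\newcommand{\Ad}{\textnormal{Ad}}
\newcommand{\SL}{\textnormal{SL}}
\newcommand{\tr}{\textnormal{tr}}
\newcommand{\rist}{\textnormal{rist}}

\numberwithin{equation}{section}

\title{The Modular Isomorphism Problem For Pro-$p$ Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\newtheorem{defn}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
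\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corol}[equation]{Corollary}

\maketitle

\section{Introduction}

Let $P$ be a finite $p$-group and $k$ a field of characteristic $p$. One of the oldest questions in modular representation theory is how much the category of $kP$-modules knows about $P$. The \emph{modular isomorphism problem}, found in Brauer's survey \cite{brauer}, asks whether $kP\iso kP'$ forces $P\iso P'$. Over the $p$-adic integers much more is true. Roggenkamp and Scott \cite{RS} (see also Weiss \cite{weiss}) proved that an isomorphism $\Z_pP\to\Z_pP'$ of augmented algebras is a group isomorphism followed by an inner automorphism. In Green's language, the associated bimodule has a twisted diagonal subgroup as vertex and has trivial source. Over $k$ this already fails for cyclic groups of odd order. The isomorphism problem itself has been answered positively only for restricted classes, such as abelian and metacyclic groups \cite{margolis}, and for $p=2$ there are counterexamples \cite{GMR}.

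MacQuarrie \cite{macq} carried vertices and sources over to the completed group algebra $k\db{G}$ of a profinite group, with Iwasawa algebras and Galois theory in view as applications. The study of these algebras and their blocks up to Morita equivalence is now well under way \cite{EFM,EM}. We show that for the main families of infinite pro-$p$ groups, the conclusion of Roggenkamp and Scott holds over the field $k$. For such groups the category of modular representations determines the group, with no help from the tensor product.

In Section \ref{prelims} we isolate a cohomological condition on a pro-$p$ group $G$, which we call \emph{rigidity}, and in Section \ref{bases section} we use it to compare two comultiplications on $k\db{G}$. The main result follows in Section \ref{vertex section}: \emph{if $G$ is rigid and $H$ is any profinite group, then every isomorphism $k\db{H}\to k\db{G}$ is a group isomorphism followed by an inner automorphism} (Theorem \ref{main}). Thus $\Out(k\db{G})\iso\Out(G)$, and every bimodule giving a Morita equivalence has twisted diagonal vertex and trivial source (Theorem \ref{vertex theorem}). Section \ref{centralizer section} gives a criterion for rigidity in terms of centralizers. In the remaining sections we prove that the following pro-$p$ groups are rigid:
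\begin{itemize}
\item $p$-adic analytic groups whose non-trivial conjugacy classes have dimension at least $2$, among them all open pro-$p$ subgroups with trivial centre of semisimple $p$-adic groups (Theorem \ref{analytic} and Corollary \ref{reductive});
\item open pro-$p$ subgroups of $\SL_n(\F_q\db{t})$ for $(n,p)\neq(2,2)$, and open subgroups of the Nottingham group for $p$ odd (Theorem \ref{char p});
\item weakly branch groups (Theorem \ref{branch});
\item the Galois group of the maximal pro-$p$ extension of any number field containing the $p$th roots of unity (Theorem \ref{galois}).
\end{itemize}
A relative form of the argument allows for a centre. It shows that \emph{every open pro-$p$ subgroup of a connected reductive $p$-adic group is determined by its mod $p$ Iwasawa algebra} (Corollary \ref{reductive}). We know of no earlier solution of the isomorphism problem over a field for these families. We do not treat groups such as $\SL_n(\Z_p)$ that are only virtually pro-$p$, and we do not settle the isomorphism problem for analytic groups with conjugacy classes of dimension $1$.

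The plan of conjugating one comultiplication into another and then trivializing the conjugating element comes from Drinfeld's theory of twists \cite{drinfeld}. Ioana, Popa and Vaes \cite{IPV} used it to recover certain discrete groups from their von Neumann algebras. Lemma \ref{twist} is a form of the uniqueness of fibre functors \cite{DM}. Our contribution is that in characteristic $p$ the conjugating element can be built infinitesimally, and that the obstructions vanish for the groups above. The degree zero part of this vanishing concerns the centre of $k\db{G}$ and is known \cite{ardakov,MS}. For an analogous isomorphism theorem in characteristic zero, proved by different means, see \cite{CPRW}.

Background on profinite groups and their homology can be found in \cite{ribzal,serre}, on pseudocompact algebras in \cite{brumer}, on analytic groups in \cite{DDMS,lazard}, and on branch groups and the Nottingham group in \cite{horizons}.

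\section{Preliminaries}\label{prelims}

From now on $k$ is an arbitrary field of characteristic $p$ and $G$ is a pro-$p$ group, not necessarily finitely generated. Unless we say otherwise, algebras and modules are \emph{pseudocompact}, meaning that they are inverse limits of finite dimensional discrete ones. For finite $k$ these are the profinite objects of \cite{macq}. Homomorphisms and cocycles are continuous and subgroups are closed. Pseudocompact vector spaces are dual to discrete ones. Hence closed subspaces have closed complements, and a filtered family of non-empty closed affine subspaces has non-empty intersection. We refer to the last property as \emph{linear compactness}. The symbol $\ctens$ denotes the completed tensor product over $k$.

For a profinite space $X$, let $C(X,k)$ be the discrete algebra of locally constant functions and let $k\db{X}$ be its dual. The elements of $k\db{X}$ are the finitely additive $k$-valued measures on the clopen subsets of $X$, and we identify each point of $X$ with its point mass. We have $k\db{X}\ctens k\db{Y}=k\db{X\times Y}$. The total mass is denoted by $\eps:k\db{X}\to k$, and the map induced by the diagonal by $\Delta:k\db{X}\to k\db{X}\ctens k\db{X}$.

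\begin{lemma}\label{supports}
Let $f:X\to Y$ be a map of profinite spaces, $\mu\in k\db{X}$ and $y\in Y$.
\begin{enumerate}
\item $\mu\in X$ if and only if $\Delta(\mu)=\mu\otimes\mu$ and $\eps(\mu)=1$.
\item $\mu\in k\db{f^{-1}(y)}$ if and only if $(1\otimes f)\Delta(\mu)=\mu\otimes y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions in 1 say that $\mu$ is an algebra homomorphism $C(X,k)\to k$, and these are the evaluations. The equation in 2 says that $\mu(A\cap f^{-1}(B))=\mu(A)1_B(y)$ for all clopen $A\subseteq X$ and $B\subseteq Y$. It clearly holds when $\mu$ is supported on $f^{-1}(y)$. Conversely, if $A$ misses $f^{-1}(y)$, then a neighbourhood $B$ of $y$ missing $f(A)$ shows that $\mu(A)=0$.
\end{proof}

The algebra $k\db{G}$ is local, with maximal ideal $\m=\ker\eps$. When $G$ is finitely generated its topology is the $\m$-adic one.

\begin{defn}
A $k\db{G}$-module $M$ is \emph{negligible} (for $G$) if $H^0(G,M)=H^1(G,M)=0$. Equivalently, every cocycle $G\to M$ has the form $g\mapsto gm-m$ for exactly one $m\in M$.
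\end{defn}

\begin{lemma}\label{negligible basics}
Let $M$ be a $k\db{G}$-module.
\begin{enumerate}
\item If $M$ is an inverse limit or a finite direct sum of negligible modules, then $M$ is negligible.
\item If $M$ is negligible for a normal subgroup $L$ of $G$, then it is negligible for $G$.
\item If $M$ is the inverse limit of quotients $M_j$ and $i\leq1$, then a class in $H^i(G,M)$ that vanishes in every $H^i(G,M_j)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
In 1 the elements $m$ found at each stage are unique, and so compatible. In 2 we may subtract a coboundary from a given cocycle $c$ and assume that $c$ vanishes on $L$. Then $lc(g)=c(lg)=c(g\cdot g^{-1}lg)=c(g)$ for $l\in L$, so $c(g)\in M^L=0$. Part 3 is clear for $i=0$. For $i=1$, the elements of $M$ whose coboundary agrees with the given cocycle in $M_j$ form a non-empty closed affine subspace, and linear compactness applies.
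\end{proof}

\begin{defn}
Let $N$ be a normal subgroup of $G$, and let $G$ act by conjugation on the vector space $k\db{G}/k\db{N}$. We say that $G$ is \emph{rigid relative to $N$} if this module is negligible for every field $k$ of characteristic $p$. When $N=1$ we say that $G$ is \emph{rigid}.
\end{defn}

In ring theoretic terms, $G$ is rigid when $k\db{G}$ has centre $k$ and every derivation $k\db{G}\to\m$ is inner.

\begin{lemma}\label{away from N}
Suppose that $k\db{G\setminus W}$ is negligible under conjugation, for every $k$ and every $W$ in a cofinal family of open normal subgroups containing $N$. Then $G$ is rigid relative to $N$.
\end{lemma}

\begin{proof}
A locally constant function that vanishes on $N$ vanishes on some $W$. Dually, $k\db{G}/k\db{N}$ is the inverse limit of the modules $k\db{G\setminus W}$.
\end{proof}

\section{Group Bases}\label{bases section}

A \emph{group basis} of $k\db{G}$ is a profinite subgroup $H$ of its group of units for which the induced map $k\db{H}\to k\db{G}$ is an isomorphism. Since $\eps$ is the only algebra homomorphism $k\db{G}\to k$, it is also the augmentation of $k\db{H}$. In particular $H\subseteq1+\m$ is a pro-$p$ group.

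In this section $G$ is rigid relative to $N$. We put
$$\Lambda=k\db{G},\qquad R=k\db{N},\qquad\bar\Lambda=k\db{G/N}.$$
Let $\pi:\Lambda\to\bar\Lambda$ be the projection and let $\bar\Delta$ be the comultiplication of $\bar\Lambda$. Write $\delta=(1\otimes\pi)\Delta$, so that $\delta(g)=g\otimes\pi(g)$ for $g\in G$. We also fix a closed complement $T$ to $R$ in $\Lambda$ with $T\subseteq\m$.

Let $A$ be a local algebra with maximal ideal $\mathfrak a$ and residue field $k$. A \emph{deformation over $A$} is a group homomorphism $\rho:G\to(A\ctens\Lambda)^\times$ with $\rho(g)\equiv1\otimes g$ modulo $\mathfrak a\ctens\Lambda$. It is \emph{homogeneous} if $\rho(g)\in A\ctens Rg$ for all $g\in G$.

\begin{lemma}\label{deformations}
Let $\rho$ and $\rho'$ be deformations over $A$.
\begin{enumerate}
\item There is a unique $J\in1+\mathfrak a\ctens T$ such that $J^{-1}\rho J$ is homogeneous.
\item If $\rho,\rho'$ are homogeneous and $y\in A\ctens\Lambda$ satisfies $y\rho(g)=\rho'(g)y$ for all $g$, then $y\in A\ctens R$.
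\end{enumerate}
\end{lemma}

\begin{proof}
Both statements pass to inverse limits, the first because of its uniqueness. We therefore take $A$ finite dimensional and use induction on $\dim A$. For $A=k$ the first is trivial and the second says that $(\Lambda/R)^G=0$. Otherwise choose $0\neq s\in\mathfrak a$ with $s\mathfrak a=\mathfrak as=0$. We write ${}^gx$ for the conjugate of $x$ by $g$ or by $1\otimes g$.

Let $J_0\in1+\mathfrak a\otimes T$ lift the solution of 1 over $A/ks$. Any solution over $A$ must have the form $J_0+s\otimes t=J_0(1+s\otimes t)$ with $t\in T$. We can write
$$J_0^{-1}\rho(g)J_0=(r_g+s\otimes c(g))(1\otimes g),\qquad r_g\in1+\mathfrak a\otimes R,\quad c(g)\in T,$$
with $c$ continuous. As $\rho$ is a homomorphism,
$$r_{gh}+s\otimes c(gh)=r_g\,{}^gr_h+s\otimes(c(g)+{}^gc(h)),$$
so $c$ is a cocycle modulo $R$. Further conjugation by $1+s\otimes t$ replaces $c(g)$ with $c(g)+{}^gt-t$ modulo $R$. Since $\Lambda/R$ is negligible, exactly one $t\in T$ makes this vanish for all $g$. This proves 1.

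In 2, induction gives $y=y_0+s\otimes t$ with $y_0\in A\otimes R$ and $t\in T$. Then
$$y=\rho'(g)y\rho(g^{-1})=\rho'(g)y_0\rho(g^{-1})+s\otimes{}^gt,$$
and the first term on the right lies in $A\otimes R$. So $t$ is fixed by $G$ modulo $R$, and $t=0$.
\end{proof}

We will apply this lemma with the distinguished copy of $\Lambda$ in any position of a tensor product. For an element $J$ of a twofold tensor product we write $J_{12}=J\otimes1$ and $J_{23}=1\otimes J$. The flip of two factors is $\tau$.

\begin{lemma}\label{twist}
Let $k$ be algebraically closed and let $\Gamma$ be a pro-$p$ group. Suppose that $J\in k\db{\Gamma\times\Gamma}$ satisfies $(\eps\otimes1)(J)=1$, $\tau(J)=J$ and
$$J_{12}\,(\Delta\otimes1)(J)=J_{23}\,(1\otimes\Delta)(J).$$
Then there is a unit $v\in k\db{\Gamma}$ with $\eps(v)=1$ and $J\Delta(v)=v\otimes v$.
\end{lemma}

\begin{proof}
Suppose first that $\Gamma$ is finite. By hypothesis $x\mapsto J\Delta(x)$ is a coassociative and cocommutative comultiplication on the vector space $k\Gamma$, with counit $\eps$. Its dual is a non-zero finite dimensional commutative algebra. The homomorphisms from this algebra to $k$ form a non-empty finite set, and they are exactly the elements $v$ satisfying the two required equations. In general we take a point of the inverse limit of these sets over the finite quotients of $\Gamma$. It is a unit because $k\db{\Gamma}$ is local.
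\end{proof}

Now let $H$ be a group basis of $\Lambda$, and let $\Delta':\Lambda\to\Lambda\ctens\Lambda$ be the algebra homomorphism with $\Delta'(h)=h\otimes h$ for $h\in H$. It is coassociative and cocommutative with counit $\eps$.

\begin{prop}\label{comparison}
There is a unit $K\in\Lambda\ctens\bar\Lambda$ with $(\eps\otimes1)(K)=1$ such that the element $\bar J=(\pi\otimes1)(K)$ is fixed by $\tau$, and
\begin{align}
(1\otimes\pi)\Delta'(x)&=K\delta(x)K^{-1}\qquad(x\in\Lambda),\label{conjugate}\\
K_{12}\,(\delta\otimes1)(K)&=\bar J_{23}\,(1\otimes\bar\Delta)(K).\label{cocycle}
\end{align}
\end{prop}

\begin{proof}
Since $(\eps\otimes1)\Delta'(g)=g$, the restriction of $\Delta'$ to $G$ is a deformation over $\Lambda$. By \ref{deformations} there is $J_1\in1+\m\ctens T$ such that $\rho(g)=J_1^{-1}\Delta'(g)J_1$ lies in $\Lambda\ctens Rg$ for all $g$. As $T\subseteq\m$ we still have $(1\otimes\eps)\rho(g)=g$. So the same lemma, applied to the first factor, gives $J_2\in1+T\ctens\m$ with $J_2^{-1}\rho(g)J_2\in Rg\ctens\Lambda$.

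We claim that $J_2\in\Lambda\ctens R$. The map $g\mapsto(1\otimes\delta)\rho(g)=\rho(g)\otimes\pi(g)$ is a deformation over $\Lambda\ctens\bar\Lambda$, with the first factor distinguished. Both $(1\otimes\delta)(J_2)$ and $J_2\otimes1$ make it homogeneous, and both have the form prescribed in \ref{deformations}. Hence they are equal, and the claim follows from \ref{supports}.

Put $J=J_1J_2\in1+\m\ctens\m$ and define an algebra homomorphism by $\Delta_1(x)=J^{-1}\Delta'(x)J$. By the claim,
$$\Delta_1(g)\in Rg\ctens Rg\quad(g\in G),\qquad(\eps\otimes1)\Delta_1=(1\otimes\eps)\Delta_1=\textnormal{id}.$$
The first property implies that $\Delta_1(Rg)\subseteq Rg\ctens Rg$. It follows that each of $\Delta_1$, $\tau\Delta_1$, $(\Delta_1\otimes1)\Delta_1$ and $(1\otimes\Delta_1)\Delta_1$ restricts on $G$ to a homogeneous deformation, whichever factor is distinguished. Set
$$y=J^{-1}\tau(J),\qquad z=\big(J_{12}(\Delta_1\otimes1)(J)\big)^{-1}J_{23}(1\otimes\Delta_1)(J).$$
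Cocommutativity of $\Delta'$ says that $y$ conjugates $\tau\Delta_1$ to $\Delta_1$. Coassociativity says that $z$ conjugates $(1\otimes\Delta_1)\Delta_1$ to $(\Delta_1\otimes1)\Delta_1$. Applying the second part of \ref{deformations} in each factor, we find that $y\in R\ctens R$ and $z\in R\ctens R\ctens R$.

For $x\in Rg$ we have $\pi(x)=\eps(x)\pi(g)$. Consequently $(1\otimes\pi)\Delta_1=\delta$ and $(\pi\otimes\pi)\Delta_1=\bar\Delta\pi$. For the same reason, the evident equalities $(\eps\otimes\eps)(y)=1$ and $(1\otimes\eps\otimes\eps)(z)=1$ give $(\pi\otimes\pi)(y)=1$ and $(1\otimes\pi\otimes\pi)(z)=1$. Let $K=(1\otimes\pi)(J)$. Then \eqref{conjugate} holds by the definition of $\Delta_1$, the equation for $y$ says that $\tau(\bar J)=\bar J$, and the equation for $z$ is \eqref{cocycle}.
\end{proof}

\begin{theorem}\label{graded}
Let $k$ be algebraically closed, let $G$ be rigid relative to $N$, and let $H$ be a group basis of $k\db{G}$. After replacing $H$ by its conjugate under a suitable unit, the following hold:
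\begin{enumerate}
\item $\pi$ restricts to a surjective group homomorphism $H\to G/N$.
\item $\delta(h)=h\otimes\pi(h)$ for all $h\in H$. That is, $h$ is supported on the coset $\pi(h)$.
\item The kernel $N'$ of $H\to G/N$ satisfies $k\db{N'}=k\db{N}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $K$ and $\bar J$ from \ref{comparison}. Applying $\pi\otimes1\otimes1$ to \eqref{cocycle} shows that $\bar J$ satisfies the hypotheses of \ref{twist}. Thus $\bar J\bar\Delta(v)=v\otimes v$ for some unit $v\in\bar\Lambda$. Define a linear map
$$\gamma:\Lambda\to\Lambda\ctens\bar\Lambda,\qquad\gamma(x)=(1\otimes v^{-1})K\delta(x).$$
Using \eqref{cocycle} and $(v^{-1}\otimes v^{-1})\bar J=\bar\Delta(v^{-1})$, we obtain
\begin{align*}
(\gamma\otimes1)\gamma(x)&=(1\otimes v^{-1}\otimes v^{-1})\,K_{12}\,(\delta\otimes1)(K)\,(\delta\otimes1)\delta(x)\\
&=(1\otimes\bar\Delta(v^{-1}))\,(1\otimes\bar\Delta)(K)\,(1\otimes\bar\Delta)\delta(x)=(1\otimes\bar\Delta)\gamma(x).
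\end{align*}

We next find $u\in\Lambda$ with $\eps(u)=1$ and $\gamma(u)=u\otimes1$. For a finite quotient $F$ of $G/N$, let $\gamma_F:\Lambda\to\Lambda\otimes kF$ be the map induced by $\gamma$. Choose $w\in\Lambda$ with $\pi(w)=v$ and write $\gamma_F(w)=\sum_{f\in F}w_f\otimes f$. The identity just proved gives $\gamma_F(w_f)=w_f\otimes f$. Also $(\eps\otimes1)\gamma(w)=v^{-1}\pi(w)=1$, so $\eps(w_1)=1$. Thus each of the closed affine subspaces
$$\{x\in\Lambda\,|\,\eps(x)=1,\ \gamma_F(x)=x\otimes1\}$$
is non-empty. By linear compactness they have a common point $u$.

This $u$ is a unit with $K\delta(u)=u\otimes v$. Let $h\in H$ and $h'=u^{-1}hu$. By \eqref{conjugate},
$$\delta(h')=\delta(u)^{-1}K^{-1}(h\otimes\pi(h))K\delta(u)=h'\otimes v^{-1}\pi(h)v.$$
Applying $\eps\otimes1$ identifies the second factor as $\pi(h')$. Applying $\pi\otimes1$ then gives $\bar\Delta(\pi(h'))=\pi(h')\otimes\pi(h')$, so $\pi(h')\in G/N$ by \ref{supports}.

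Replace $H$ by $u^{-1}Hu$. The closed subgroup $\pi(H)$ of $G/N$ spans a dense subspace of $\bar\Lambda$, so it is all of $G/N$. This proves 1 and 2. Finally, \ref{supports} applied to $G\to G/N$ and to $H\to G/N$ shows that $k\db{N}$ and $k\db{N'}$ both equal $\{x\,|\,\delta(x)=x\otimes1\}$.
\end{proof}

\section{Isomorphisms, Vertices And Sources}\label{vertex section}

When $N=1$ no condition on the field is needed. We write $\Out(k\db{G})$ for the group of $k$-algebra automorphisms modulo the inner ones.

\begin{theorem}\label{main}
Let $G$ be a rigid pro-$p$ group, $H$ a profinite group, and $k$ a field of characteristic $p$. For every algebra isomorphism $\alpha:k\db{H}\to k\db{G}$ there are a group isomorphism $\varphi:H\to G$ and a unit $u\in k\db{G}$ such that
$$\alpha(h)=u\varphi(h)u^{-1}\qquad(h\in H).$$
Moreover the natural map $\Out(G)\to\Out(k\db{G})$ is an isomorphism.
\end{theorem}

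\begin{proof}
Let $\bar k$ be an algebraic closure of $k$. Extending scalars on every finite dimensional quotient, we see that $\alpha(H)$ is a group basis of $\bar k\db{G}$. By \ref{graded} with $N=1$, there are an isomorphism $\varphi:H\to G$ and an element $u'\in\bar k\db{G}$ with $\eps(u')=1$ and $\alpha(h)u'=u'\varphi(h)$. Choose a $k$-linear map $\bar k\to k$ fixing $1$. Applied to the values of measures, it gives a map $\bar k\db{G}\to k\db{G}$ of $k\db{G}$-bimodules. The image $u$ of $u'$ satisfies the same equations and has $\eps(u)=1$, so it is a unit.

It remains to see that $\Out(G)\to\Out(k\db{G})$ is injective, and here we follow Coleman \cite{coleman}. Suppose that $\varphi$ is an automorphism of $G$ and that $\varphi(g)ug^{-1}=u$ for a unit $u$ and all $g$. For $W$ open and normal, the coefficients of the image of $u$ in $k[G/W]$ are constant on the orbits of the action $x\mapsto\varphi(g)xg^{-1}$. Their sum is non-zero, so some orbit is a single point. By compactness there is a fixed point $x\in G$, and $\varphi$ is conjugation by $x$.
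\end{proof}

If $G$ is finitely generated, then $\alpha$ need not be assumed continuous. Indeed $H$ is then a pro-$p$ group whose Frattini quotient has dimension at most $\dim\m/\m^2$, and both topologies are defined by the powers of the maximal ideal.

The theorem determines the vertices and sources, in the sense of \cite{macq}, of the bimodules that realize Morita equivalences. As usual a $k\db{G}$-$k\db{H}$-bimodule is regarded as a $k\db{G\times H}$-module.

\begin{theorem}\label{vertex theorem}
Let $k$ be finite, $G$ a rigid pro-$p$ group and $H$ a profinite group. Let $M$ be a profinite bimodule such that $M\ctens_{k\db{H}}-$ is an equivalence from profinite $k\db{H}$-modules to profinite $k\db{G}$-modules. Then there is an isomorphism $\varphi:H\to G$ such that
$$M\iso k\!\uparrow_Q^{G\times H},\qquad Q=\{(\varphi(h),h)\,|\,h\in H\}.$$
The module $M$ has vertex $Q$, and the trivial module is a source.
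\end{theorem}

\begin{proof}
The group $H$ has only one simple module, so it is pro-$p$ and $k\db{H}$ is an indecomposable projective module. Its image $M$ is therefore indecomposable and projective over $k\db{G}$, and we may identify it with $k\db{G}$ as a left module. The right action is then given by a homomorphism $\alpha:k\db{H}\to k\db{G}$, which is bijective because the functor is fully faithful. Take $u$ and $\varphi$ from \ref{main}. The element $u^{-1}\in M$ is fixed by $Q$ and generates $M$ freely over $k\db{G}$. This gives the stated isomorphism.

Thus $M$ is relatively $Q$-projective. Suppose that it is also projective relative to a proper subgroup $Q'$ of $Q$. Choose an open normal subgroup $W$ of $G\times H$ with $Q'W\neq QW$. By \cite[2.6, 3.7]{macq} the coinvariant module $M_W=k[(G\times H)/QW]$ is relatively $Q'W$-projective. This is impossible, because the vertices of a transitive permutation module for a finite $p$-group are the point stabilizers.
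\end{proof}

There is also a consequence for finite groups. For a pro-$p$ group $P$ let $I(P)$ be the augmentation ideal of $\F_p\db{P}$. When $P$ is finitely generated, let $D_n(P)=P\cap(1+I(P)^n)$ be the $n$th dimension subgroup.

\begin{corol}\label{finite}
Let $G$ be finitely generated and rigid. For every $n$ there is an $m$ with the following property. If $W\leq D_m(G)$ is open and normal in $G$, and $P$ is a finite group with $\F_pP\iso\F_p[G/W]$, then $P/D_n(P)\iso G/D_n(G)$.
\end{corol}

\begin{proof}
Suppose that there is a counterexample $P_m$ for every $m\geq2$. These $p$-groups have the same number of generators as $G$, so $P_m=F/S_m$ for one finitely generated free pro-$p$ group $F$. Each $F/D_j(F)$ is finite. Along a subsequence we may therefore assume that, for every $j$, the subgroup $S_mD_j(F)$ is eventually equal to a fixed $S^{(j)}$. The group $H=\varprojlim F/S^{(j)}$ then has $H/D_j(H)\iso P_m/D_j(P_m)$ for all large $m$ in the subsequence. It follows that $\F_p\db{H}/I(H)^j\iso\F_p\db{G}/I(G)^j$ for all $j$. The sets of such isomorphisms are finite and non-empty, so $\F_p\db{H}\iso\F_p\db{G}$. Now \ref{main} gives $H\iso G$, and the case $j=n$ is a contradiction.
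\end{proof}

\section{Centralizers}\label{centralizer section}

We now need a way to recognize rigid groups. Homology and cohomology groups written without coefficients have coefficients in $\F_p$, so that $H_1(U)=U/\Phi(U)$ for a pro-$p$ group $U$. For a subgroup $C$ of $G$ put
$$T_i(G,C)=\varinjlim_UH_i(U),$$
where $U$ runs through the open subgroups containing $C$ and the maps are the transfers. Thus $T_0(G,C)=0$ exactly when $C$ has infinite index.

\begin{defn}
The subgroup $C$ is \emph{thin} in $G$ if $T_0(G,C)=T_1(G,C)=0$.
\end{defn}

\begin{prop}\label{orbits}
Let $X$ be a profinite $G$-space and let $i\in\{0,1\}$. If $T_i(G,G_x)=0$ for every point stabilizer $G_x$, then $H^i(G,k\db{X})=0$. In particular $k\db{X}$ is negligible if all stabilizers are thin.
\end{prop}

\begin{proof}
For a discrete $\F_p\db{G}$-module $B$, let $t(B)$ be the direct limit of the abstract groups $H_i(G,B')$ over the finite submodules $B'$ of $B$. This is an additive functor commuting with direct limits. By Shapiro's lemma $t(C(Gx,\F_p))=T_i(G,G_x)=0$ for each $x\in X$.

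The module $C(Gx,\F_p)$ is the direct limit of the $C(X',\F_p)$ over the invariant clopen neighbourhoods $X'$ of $Gx$. So a given element of $t(C(X,\F_p))$ restricts to zero on such a neighbourhood of each orbit. Finitely many of these cover $X$, and we may shrink them to be disjoint. Hence $t(C(X,\F_p))=0$.

A class in $H^i(G,k\db{X})$ has compatible images in the groups
$$H^i(G,k[Y])=\Hom_{\textnormal{cts}}\big(H_i(G,C(Y,\F_p)),k\big),$$
where $Y$ runs through the finite quotient $G$-sets of $X$. Together these images define a homomorphism on $t(C(X,\F_p))=0$, so they all vanish. The class is zero by \ref{negligible basics}.
\end{proof}

\begin{corol}\label{criterion}
Let $N$ and $L$ be normal subgroups of $G$. If the centralizer $C_L(g)$ is thin in $L$ for every $g\in G\setminus N$, then $G$ is rigid relative to $N$.
\end{corol}

\begin{proof}
For $W\geq N$ open and normal, $k\db{G\setminus W}$ is negligible for $L$ by \ref{orbits}. Now use \ref{negligible basics} and \ref{away from N}.
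\end{proof}

The next three lemmas supply thin subgroups.

\begin{lemma}\label{thin PD}
Let $G$ be a Poincar\'e group of dimension $n$. A subgroup $C$ of cohomological dimension at most $n-2$ is thin.
\end{lemma}

\begin{proof}
Every open subgroup $U$ is a Poincar\'e group of dimension $n$, and corestriction is an isomorphism in degree $n$ \cite[I.4.5]{serre}. The cup product identifies $H_i(U)$ with $H^{n-i}(U)$, and by the projection formula it identifies transfer with restriction. So $T_i(G,C)\iso H^{n-i}(C)$, which vanishes for $i\leq1$.
\end{proof}

\begin{lemma}\label{thin product}
The trivial subgroup is thin in a direct product of two infinite pro-$p$ groups.
\end{lemma}

\begin{proof}
Let $U_1,U_2$ be open in the two factors and let $W_j$ be a proper open subgroup of $U_j$. The transfer from $U_1\times U_2$ to $U_1\times W_2$ raises each element of $U_1$ to the power $|U_2:W_2|$, and so kills its class. By symmetry the transfer to $W_1\times W_2$ is zero on $H_1(U_1\times U_2)$.
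\end{proof}

\begin{lemma}\label{thin filtration}
Let $(G_i)$ be a descending chain of open normal subgroups of $G$ with trivial intersection, and let $C\leq G$. Suppose that for all sufficiently large $i$ and $j$,
$$[G_i,G_j]\leq G_{i+j},\qquad G_{3i}\leq\Phi(G_i)\leq G_{2i},\qquad CG_i\neq CG_{i+2}.$$
Then $C$ is thin.
\end{lemma}

\begin{proof}
Clearly $C$ has infinite index. For large $n$ put
$$U=CG_n,\quad U'=CG_{n+2},\quad U''=CG_{2n},\qquad B'=G_n\cap U',\quad B''=G_n\cap U''.$$
It suffices to show that the transfer $H_1(U)\to H_1(U'')$ is zero.

The composite $H_1(U)\to H_1(U')\to H_1(U)$ of transfer and inclusion is multiplication by $|U:U'|$, so it is zero. Since $U'/B'\iso U/G_n$, the image of the first map dies in $H_1(U'/B')$, and hence lies in the image of $H_1(B')$. We have $U'=B'U''$ and $B'\cap U''=B''$. By the double coset formula it is therefore enough to show that the transfer $H_1(B')\to H_1(B'')$ is zero.

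As $G_n/G_{2n}$ is elementary abelian, so is $B'/B''$. Its order is $|U':U''|=p^r$, where $r\geq6$ for large $n$. Given $b\in B'$, choose a subgroup $B/B''$ of order $p$ containing the image of $b$. Let $e_1,\ldots,e_{r-1}\in B'$ give a basis of a complement. By the double coset formula the transfer of $b$ is
$$(e_1-1)^{p-1}\cdots(e_{r-1}-1)^{p-1}\,\tr^B_{B''}(b)\in H_1(B''),$$
where the $e_j$ act by conjugation. Each operator $e_j-1$ replaces a representative by its commutator with an element of $G_n$. Since $B''\leq G_n$, the result is represented by an element of $G_{6n}\leq\Phi(G_{2n})\leq\Phi(B'')$, and so it is zero.
\end{proof}

\section{Iwasawa Algebras}\label{iwasawa section}

Let $G$ be $p$-adic analytic. The \emph{dimension} of the conjugacy class of $g$ is $\dim G-\dim C_G(g)$. It equals the rank of $\Ad(g)-1$ on the Lie algebra of $G$.

\begin{theorem}\label{analytic}
A $p$-adic analytic pro-$p$ group $G$ is rigid relative to any normal subgroup that contains all conjugacy classes of dimension at most $1$.
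\end{theorem}

\begin{proof}
Let $L$ be an open normal uniform subgroup. By Lazard's theorem \cite[V.2.5.8]{lazard}, $L$ is a Poincar\'e group of dimension $\dim G$, and each subgroup $C$ of $L$ has cohomological dimension $\dim C$. The result follows from \ref{thin PD} and \ref{criterion}.
\end{proof}

When $G$ has a centre, automorphisms of $k\db{G}$ need not come from the group, as $k\db{\Z_p}=k\db{t}$ shows. Even so, we can recover $G$ with the help of a standard lemma.

\begin{lemma}\label{complement}
Two isomorphic direct summands $Z,Z'$ of a finitely generated $\Z_p$-module $E$ have a common complement.
\end{lemma}

\begin{proof}
Let $\iota,\iota':Z\to E$ be split injections with images $Z,Z'$ and retractions $r,r'$. In the semilocal ring $S=\End(Z)$ put $a=r\iota'$ and $b=1-r'\iota a$, so that $Sa+Sb=S$. By Bass's theorem \cite[20.9]{lam} there is $t\in S$ with $a+tb$ invertible. The map $s=r+tr'(1-\iota r)$ satisfies $s\iota=1$ and $s\iota'=a+tb$, so its kernel is a complement to both summands.
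\end{proof}

\begin{theorem}\label{centre}
Let $G$ be a $p$-adic analytic pro-$p$ group in which every non-central conjugacy class has dimension at least $2$. If $H$ is a profinite group with $k\db{H}\iso k\db{G}$ for some field $k$ of characteristic $p$, then $H\iso G$.
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed. By \ref{analytic}, $G$ is rigid relative to its centre $Z$, so we may take $H$ to be a group basis with the properties listed in \ref{graded}. Let $Z'$ be the kernel of $H\to G/Z$. Then $R=k\db{Z}=k\db{Z'}$ is a central subalgebra.

Let $\Gamma$ be the closed subgroup of $1+\m$ generated by $G$ and $H$. Its image in each $k[G/W]$, with $W$ open and normal, is finitely generated, nilpotent and of $p$-power exponent. Hence $\Gamma$ is a pro-$p$ group. It is finitely generated, since $G$ and $H$ each have $\dim\m/\m^2$ generators. The map $\pi$ sends $\Gamma$ onto $G/Z$, and we call the kernel $E$. Every $x\in\Gamma$ satisfies $\delta(x)=x\otimes\pi(x)$, so $E\subseteq R$ is central. The analytic group $G/Z$ is finitely presented, so $E$ is a finitely generated $\Z_p$-module. We have
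$$\Gamma=GE=HE,\qquad G\cap E=Z,\qquad H\cap E=Z'.$$

The $p^j$th powers in $R$ form the subalgebra $k\db{Z^{p^j}}=k\db{Z'^{p^j}}$. This has two consequences. First, $Z^{p^j}$ and $Z'^{p^j}$ need the same number of generators for each $j$, so $Z\iso Z'$, as in Deskins's theorem \cite{deskins}. Secondly $Z\cap E^{p^j}=Z^{p^j}$, so $Z$ is pure in $E$ and is therefore a direct summand. The same holds for $Z'$. Let $E_0$ be a common complement, given by \ref{complement}. Then both $G$ and $H$ map isomorphically onto $\Gamma/E_0$.
\end{proof}

\begin{corol}\label{reductive}
Let $\mathbf G$ be a connected reductive group over a finite extension $F$ of $\Q_p$, and let $G$ be an open pro-$p$ subgroup of $\mathbf G(F)$. Then $G$ is determined among profinite groups by the algebra $k\db{G}$. If $G$ has trivial centre, then it is rigid.
\end{corol}

\begin{proof}
Let $g\in G$ be non-central. Then $\Ad(g)$ is non-trivial on the derived Lie algebra of $\mathbf G$. It preserves the Killing form there, and it has determinant $1$ because $\mathbf G$ is connected. In characteristic zero an isometry $\sigma$ with $\sigma-1$ of rank $1$ is a reflection, of determinant $-1$. So $\Ad(g)-1$ has rank at least $2$, and \ref{analytic} and \ref{centre} apply.
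\end{proof}

This covers all principal congruence subgroups and pro-$p$ Iwahori subgroups, for every $p$. The proof of \ref{finite} applies unchanged to the groups of \ref{centre}.

Some hypothesis on conjugacy classes is needed. If $P,P'$ are the non-isomorphic $2$-groups of \cite{GMR} and $L$ is any uniform pro-$2$ group, then $P\times L$ and $P'\times L$ are non-isomorphic and have isomorphic completed group algebras. Classes of dimension $1$ are enough to spoil the stronger conclusion of \ref{main}:

\begin{prop}
Let $G=\Z_p\rtimes(1+p^2\Z_p)$, in which every non-trivial conjugacy class has dimension $1$. Then $\Out(G)\to\Out(k\db{G})$ is not surjective.
\end{prop}

\begin{proof}
Let $a$ generate the normal subgroup $\Z_p$ and put $t=a-1$. This is a normal element of the domain $k\db{G}$, so the equation $xt=t\beta(x)$ defines an automorphism $\beta$. Suppose that $\beta(g)=u\varphi(g)u^{-1}$ for a unit $u$ and an automorphism $\varphi$ of $G$. Then $y=tu$ is a non-zero measure invariant under the action $x\mapsto gx\varphi(g)^{-1}$. By \ref{orbits} some $x\in G$ has open stabilizer. Roots are unique in the uniform group $G$, so $\varphi(g)=x^{-1}gx$ for all $g$. Hence $yx^{-1}$ is a non-zero central element of $\m$. But \ref{orbits}, applied to conjugation on the sets $G\setminus W$, shows that the centre is $k$.
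\end{proof}

\section{Non-Analytic Groups}\label{non-analytic section}

Let $q$ be a power of $p$. The \emph{Nottingham group} over $\F_q$ consists of the power series $t+a_2t^2+\cdots$ under substitution.

\begin{theorem}\label{char p}
The following groups are rigid:
\begin{enumerate}
\item open pro-$p$ subgroups of $\SL_n(\F_q\db{t})$, where $n\geq2$ and $(n,p)\neq(2,2)$;
\item open subgroups of the Nottingham group over $\F_q$, where $p$ is odd.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G$ be one of these groups and let $C$ be the centralizer of an element $g\neq1$. By \ref{criterion} it is enough to check the hypotheses of \ref{thin filtration}.

In the first case let $G_i$ be the congruence subgroup of level $t^i$, which lies in $G$ for large $i$. Then $[G_i,G_j]\leq G_{i+j}$ and $G_i/G_{2i}$ is elementary abelian. Each $G_i/G_{i+1}$ is a copy of $\mathfrak{sl}_n(\F_q)$, and commutators induce the Lie bracket. This Lie algebra is perfect, so $\Phi(G_i)=G_{2i}$. Scalar matrices of determinant $1$ have order prime to $p$, so $g$ is not scalar. Write $g=g_{11}+t^ey$ with $y$ integral and non-zero modulo $t$. As $y_{11}=0$, the reduction $\bar y$ is not scalar. The image of $C\cap G_i$ in $\mathfrak{sl}_n(\F_q)$ commutes with $\bar y$. It is therefore proper, since $\mathfrak{sl}_n(\F_q)$ generates the full matrix algebra. Thus $CG_i\neq CG_{i+1}$.

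In the second case let $G_i$ consist of the series congruent to $t$ modulo $t^{i+1}$. Again $[G_i,G_j]\leq G_{i+j}$ and $G_i/G_{2i}$ is elementary abelian. The commutator of $t+at^{i+1}+\cdots$ and $t+bt^{j+1}+\cdots$ is
$$t\pm(i-j)ab\,t^{i+j+1}+\cdots.$$
Let $l>2i$. As $p$ is odd, one of the pairs $(i,l-i)$ and $(i+1,l-i-1)$ has entries that are distinct modulo $p$. So $\Phi(G_i)$ covers $G_l/G_{l+1}$, and hence contains $G_{2i+1}$. If $g\in G_e\setminus G_{e+1}$, the same formula shows that $C\cap G_i\leq G_{i+1}$ whenever $i\not\equiv e$ modulo $p$. Thus $CG_i\neq CG_{i+2}$ for all large $i$.
\end{proof}

Next consider a locally finite rooted tree in which each vertex has at least two children, and a closed subgroup $G$ of its automorphism group. For a vertex $v$ let $\rist(v)$ be the subgroup of $G$ that fixes everything outside the subtree below $v$. A \emph{weakly branch} group is such a $G$ that is transitive on each level and has $\rist(v)\neq1$ for all $v$. The groups $\rist(v)$ are then infinite. Examples include the iterated wreath product of cyclic groups of order $p$, and the closures of the Grigorchuk and Gupta--Sidki groups.

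\begin{theorem}\label{branch}
Every weakly branch pro-$p$ group is rigid.
\end{theorem}

\begin{proof}
Let $W_n$ be the pointwise stabilizer of level $n$ and let $Y\neq W_n$ be one of its cosets. There is a vertex $v$ of level $n$ that is moved by every $y\in Y$. An element of $\rist(v)$ commuting with $y$ lies in $\rist(v)\cap\rist(yv)=1$, so $\rist(v)$ acts freely on $Y$ by conjugation. So does its subgroup $L=\rist(v_1)\times\rist(v_2)$, where $v_1,v_2$ are two children of $v$. By \ref{thin product} and \ref{orbits} the module $k\db{Y}$ is negligible for $L$. Since $L$ is normal in $W_{n+1}$, it is negligible for $W_{n+1}$. Summing over the cosets, $k\db{G\setminus W_n}$ is negligible for $W_{n+1}$, and hence for $G$. Now apply \ref{away from N}.
\end{proof}

\section{Galois Groups}\label{galois section}

In this section $F$ is a number field containing the $p$th roots of unity, $F(p)$ is its maximal pro-$p$ extension, and $G=\textnormal{Gal}(F(p)/F)$. By a \emph{prime} we mean a finite prime $w$ of $F(p)$ not above $p$. Its decomposition group is $D_w\leq G$. The facts we need about these subgroups are classical, and we recall their proofs.

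\begin{lemma}\label{decomposition}
Let $w$ and $w'$ be distinct primes.
\begin{enumerate}
\item $D_w$ is a torsion-free $p$-adic analytic group of dimension $2$.
\item $D_w\cap D_{w'}=1$.
\item An element of $G$ that commutes with a non-trivial element of $D_w$ lies in $D_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L/F$ be a finite subextension. By Kummer theory and the density of $L$ in $L_w$, every cyclic extension of $L_w$ of degree $p$ is generated by a $p$th root of an element of $L$. Such roots lie in $F(p)$. Hence the union of the $L_w$ is the maximal pro-$p$ extension of $F_w$. It is tamely ramified, with group $\Z_p\rtimes\Z_p$.

For 2, suppose that $1\neq\sigma\in D_w\cap D_{w'}$ and let $E$ be the fixed field of $\sigma$. Since $w$ is the only prime above $w|_E$, the restrictions of $w$ and $w'$ to $E$ differ. As $E\neq F(p)$, some $a\in E^\times$ is not a $p$th power in $E$. Choose a finite extension $L\subseteq E$ of $F(a)$ on which $w$ and $w'$ differ. By weak approximation there is $b\in L^\times$ such that $a/b$ is a $p$th power in $L_w$ and $b$ is a $p$th power in $L_{w'}$. Then $\sigma$ fixes the $p$th roots of $a/b$ and of $b$, and hence those of $a$. This contradicts the choice of $a$.

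Finally, if $x$ commutes with $1\neq\sigma\in D_w$, then $\sigma\in D_w\cap D_{xw}$, so $xw=w$.
\end{proof}

\begin{theorem}\label{galois}
The group $G=\textnormal{Gal}(F(p)/F)$ is rigid.
\end{theorem}

\begin{proof}
Let $W$ be a proper open normal subgroup and put $X=G\setminus W$. We show that $k\db{X}$ is negligible. An element with open centralizer lies in every $D_w$ by \ref{decomposition}, and so is trivial. Thus $H^0(G,k\db{X})=0$ by \ref{orbits}.

Let $W_0\leq W$ be open and normal, and let $p^e$ be the exponent of $G/W_0$. Choose $e+2$ rational primes $\ell\equiv1$ modulo $p^e$ that are unramified in the fixed field of $W_0$. Adjoining the subfields of degree $p^e$ of the corresponding cyclotomic fields, we obtain an open normal subgroup $W_1\leq W_0$ with
$$G/W_1\iso G/W_0\times A,\qquad A=(\Z/p^e)^{e+2}.$$
These subgroups $W_1$ are cofinal. By \ref{negligible basics} it suffices to show that any cocycle $c:G\to k\db{X}$ becomes a coboundary in $k[X/W_1]$.

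Fix a coset $Y=xW_1\subseteq X$ and let $U$ be its stabilizer under conjugation. By Shapiro's lemma we must show that the homomorphism
$$c_Y:U\to k,\qquad c_Y(u)=c(u)(Y)$$
is zero. It vanishes on some open normal subgroup $W_2$ of $G$ contained in $W_1$. We use bars for images in $G/W_1$.

Suppose that $u\in U$ and $\bar x\notin\langle\bar u\rangle$. By Chebotarev's theorem there is a prime $w$ with $D_wW_2=\langle u\rangle W_2$. Then $D_w\leq U$ and $D_w\cap Y=\emptyset$, so by \ref{decomposition} the group $D_w$ acts freely on $Y$. It is a Poincar\'e group of dimension $2$, so $H^1(D_w,k\db{Y})=0$ by \ref{thin PD} and \ref{orbits}. The values of a coboundary have total mass zero. Hence $c_Y$ vanishes on $D_w$, and $c_Y(u)=0$.

It remains to count the other elements of $U$. If $\bar x\in\langle\bar u\rangle$, then $\bar x=\bar u^j$ for some $0<j<p^e$. For fixed $j$ this confines the $A$-component of $\bar u$ to a coset of the subgroup killed by $p^{e-1}$, which has index $p^{e+2}$ in $A$. Since $U/W_1$ contains the central factor $A$, such $\bar u$ make up a proportion less than $p^{-2}$ of $U/W_1$. So the kernel of $c_Y$ contains more than half of the finite group $U/W_2$, and $c_Y=0$.
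\end{proof}

\begin{thebibliography}{99}

\bibitem{ardakov} K. Ardakov. The centre of completed group algebras of pro-$p$ groups. \emph{Doc. Math.} 9 (2004), 599--606.

\bibitem{brauer} R. Brauer. Representations of finite groups. In \emph{Lectures on Modern Mathematics, Vol. I}, 133--175. Wiley, 1963.

\bibitem{brumer} A. Brumer. Pseudocompact algebras, profinite groups and class formations. \emph{J. Algebra} 4 (1966), 442--470.

\bibitem{CPRW} R. Campos, D. Petersen, D. Robert-Nicoud and F. Wierstra. Lie, associative and commutative quasi-isomorphism. \emph{Acta Math.} 233 (2024), 195--238.

\bibitem{coleman} D.B. Coleman. On the modular group ring of a $p$-group. \emph{Proc. Amer. Math. Soc.} 15 (1964), 511--514.

\bibitem{DM} P. Deligne and J.S. Milne. Tannakian categories. In \emph{Hodge Cycles, Motives, and Shimura Varieties}, Lecture Notes in Math. 900. Springer, 1982.

\bibitem{deskins} W.E. Deskins. Finite abelian groups with isomorphic group algebras. \emph{Duke Math. J.} 23 (1956), 35--40.

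\bibitem{DDMS} J.D. Dixon, M.P.F. du Sautoy, A. Mann and D. Segal. \emph{Analytic Pro-$p$ Groups}, second edition. Cambridge University Press, 1999.

\bibitem{drinfeld} V.G. Drinfeld. Quasi-Hopf algebras. \emph{Leningrad Math. J.} 1 (1990), 1419--1457.

\bibitem{horizons} M. du Sautoy, D. Segal and A. Shalev (editors). \emph{New Horizons in pro-$p$ Groups}. Birkh\"auser, 2000.

\bibitem{EFM} F. Eisele, R.J. Franquiz Flores and J.W. MacQuarrie. Block pro-fusion systems for profinite groups and blocks with infinite dihedral defect groups. arXiv:2504.09286.

\bibitem{EM} F. Eisele and J.W. MacQuarrie. Finiteness properties of profinite blocks and blocks with defect group $\Z_p^n$. arXiv:2609.32587.

\bibitem{GMR} D. Garc\'ia-Lucas, L. Margolis and \'A. del R\'io. Non-isomorphic $2$-groups with isomorphic modular group algebras. \emph{J. Reine Angew. Math.} 783 (2022), 269--274.

\bibitem{IPV} A. Ioana, S. Popa and S. Vaes. A class of superrigid group von Neumann algebras. \emph{Ann. of Math.} 178 (2013), 231--286.

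\bibitem{lam} T.Y. Lam. \emph{A First Course in Noncommutative Rings}, second edition. Springer, 2001.

\bibitem{lazard} M. Lazard. Groupes analytiques $p$-adiques. \emph{Publ. Math. IH\'ES} 26 (1965).

\bibitem{macq} J.W. MacQuarrie. Modular representations of profinite groups. \emph{J. Pure Appl. Algebra} 215 (2011), 753--763.

\bibitem{MS} J.W. MacQuarrie and P. Symonds. Blocks of profinite group algebras and the extended Brauer correspondence. arXiv:2611.29667.

\bibitem{margolis} L. Margolis. The modular isomorphism problem: a survey. \emph{Jahresber. Dtsch. Math.-Ver.} 124 (2022), 157--196.

\bibitem{ribzal} L. Ribes and P. Zalesskii. \emph{Profinite Groups}. Springer, 2000.

\bibitem{RS} K. Roggenkamp and L. Scott. Isomorphisms of $p$-adic group rings. \emph{Ann. of Math.} 126 (1987), 593--647.

\bibitem{serre} J.-P. Serre. \emph{Galois Cohomology}. Springer, 1997.

\bibitem{weiss} A. Weiss. Rigidity of $p$-adic $p$-torsion. \emph{Ann. of Math.} 127 (1988), 317--332.

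\end{thebibliography}

\end{document}
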